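\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\sx}{\mathsf x}
\newcommand{\sv}{\mathsf v}
\newcommand{\st}{\mathsf t}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Anomalous dissipation by a steady, almost Lipschitz Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a time-independent solution of the unforced incompressible Euler equations on $\T^3$ which dissipates generic passive scalars anomalously and is Lipschitz up to a power of a logarithm. Earlier Euler flows that dissipate scalars come from convex integration and are limited to H\"older exponents below $1/3$. Ours lies in $C^\alpha$ for every $\alpha<1$, conserves energy locally, and is a limit of classical steady flows. It is built from infinitely many thin vortex rings in exact equilibrium.
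\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a bounded divergence-free vector field on the torus $\T^3=(\R/4\Z)^3$, and let $\rho_\kappa$ solve
\begin{equation}\label{e:ad}
\partial_t\rho_\kappa+u\cdot\nabla\rho_\kappa=\kappa\Delta\rho_\kappa,\qquad \rho_\kappa|_{t=0}=\rho_{in}.
\end{equation}
The variance lost up to time $T$ is
\[
\cD_\kappa(T):=\kappa\int_0^T\|\nabla\rho_\kappa\|_{L^2}^2\,dt=\tfrac12\|\rho_{in}\|_{L^2}^2-\tfrac12\|\rho_\kappa(T)\|_{L^2}^2 .
\]
One speaks of \emph{anomalous dissipation} if $\cD_\kappa(T)$ does not tend to zero with $\kappa$. Burczak, Sz\'ekelyhidi and Wu \cite{BSW1} proved that this can happen when $u$ is a weak solution of the Euler equations
\begin{equation}\label{e:euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,
\end{equation}
of class $C^\beta$ with $\beta<1/3$. Both of their tools, convex integration and iterated homogenization, stop at Onsager's exponent $1/3$. This leaves a basic question. Must an ideal fluid be rough enough to dissipate its own energy in order to dissipate a scalar? We show that it need not be. It can be almost Lipschitz, and it can be steady.

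\begin{theorem}\label{t:main}
There are a time-independent weak solution $u$ of \eqref{e:euler} on $\T^3$, constants $C,m>0$ and a sequence $\kappa_n\to0$ with the following properties.
\begin{enumerate}
\item[(i)] $|u(x)-u(y)|\le C|x-y|\,\big|\log|x-y|\big|^m$ for $0<|x-y|\le\frac12$. In particular $u\in C^\alpha$ for every $\alpha<1$.
\item[(ii)] $u$ is the limit, in every $C^\alpha$ with $\alpha<1$, of steady $C^1$ solutions of \eqref{e:euler}.
\item[(iii)] For every $T>0$ there is $\rho_{in}\in C^\infty(\T^3)$ with
\begin{equation}\label{e:anomaly}
\liminf_{n\to\infty}\cD_{\kappa_n}(T)>0 .
\end{equation}
The data for which $\cD_{\kappa_n}(T)\to0$ form a proper closed subspace of $L^2$. For a residual set of data in $L^2$, and also in $C^\infty$, one has $\limsup_{\kappa\to0}\cD_\kappa(T)>0$ for all $T>0$.
\end{enumerate}
\end{theorem}

\subsection{Regularity and scope}
Part (i) is optimal up to the power of the logarithm, because a log-Lipschitz drift has a unique flow and causes no anomaly \cite{LLT}. By (ii), the flow satisfies the local energy equality $\dv\big(u(\frac12|u|^2+p)\big)=0$.

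Two limitations should be stated. As in \cite{AV,BSW1,BSW2}, we prove the anomaly along a sequence of diffusivities. Unlike in those papers, it holds for generic data and not for all data. This cannot be avoided for our flow, whose stream function is a $C^1$ first integral.

\subsection{Non-uniqueness and viscous approximation}
The proof gives an explicit datum: \eqref{e:anomaly} holds for all $T>0$ when $\rho_{in}=1_\cK$, where $\cK$ is a union of circles over a Cantor set of positive area.

\begin{corollary}\label{c:main}
Let $u$ and $\kappa_n$ be as in Theorem~\ref{t:main}, and let $\rho_{in}=1_\cK$.
\begin{enumerate}
\item[(a)] The equation $\partial_t\rho+u\cdot\nabla\rho=0$ has two bounded solutions with datum $\rho_{in}$.
\item[(b)] There are Leray solutions $v_n$ of the unforced Navier--Stokes equations, with viscosities $\nu_n\ll\kappa_n$, such that $v_n(0)\to u$ in every $C^\alpha$, $v_n\to u$ in $L^\infty_{loc}([0,\infty);L^2)$, and \eqref{e:anomaly} holds for all $T>0$ with the drift $v_n$ in place of $u$.
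\end{enumerate}
\end{corollary}

\subsection{Anomalous dissipation in PDEs}
The scalar anomaly is the starting point of the Obukhov--Corrsin theory of turbulent transport. The first deterministic examples are due to Drivas, Elgindi, Iyer and Jeong \cite{DEIJ}. They were followed by \cite{CCS,EL,HR}, and Liss, Luan and Tan \cite{LLT} recently reached every concave non-Osgood modulus. Armstrong and Vicol \cite{AV} introduced iterated homogenization, which gives dissipation spread out in time for drifts below $C^{1/3}$. It was extended in \cite{BSW2} to obtain the predicted regularity of the scalar. For random drifts see \cite{BBDM,FM}. None of these drifts is shown to solve \eqref{e:euler}; to our knowledge, that has been achieved only below the exponent $1/3$, by the method of \cite{BSW1}.

Closest to our mechanism is the work of Johansson and Sorella \cite{JS}. For each $\alpha<1$ they construct an autonomous planar field of class $C^\alpha$ with anomalous dissipation. It solves the steady Euler equations with a body force. Its streamlines branch towards a Cantor set of positive area, so that the weak Sard property of Alberti, Bianchini and Crippa \cite{ABC} fails. We take this branching picture from \cite{ABC,JS}. Failure of the weak Sard property does not by itself imply an anomaly \cite{P}, and we prove the anomaly by a test function argument.

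\subsubsection*{Our approach}
The main task is to realize such a flow with no force at all. We work with axisymmetric flows with swirl. In a meridional plane the vorticity is placed in small cores, which are the sections of thin rings. Their profiles come from the desingularization theory of vortices \cite{SVS,CLW,DY}; for rings with swirl see \cite{T,CWZ}. As in \cite{EFR}, the stream function solves different semilinear equations in different regions. The flow is steady when the force on every core vanishes. We arrange this as follows.
\begin{itemize}
\item Any \emph{radial} force on a core can be balanced by changing the swirl inside it. One equation per core remains, for the \emph{axial} force.
\item Radially oriented vortex dipoles on a line at $30^\circ$ to the axis exert no axial force on each other, but they resist bending. A chain of them acts as a stiff \emph{rod}, which can hold a prescribed distribution of vorticity in place while hardly disturbing the flow.
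\item The net force on each rod is passed to a rod of the previous generation, through two small charges which we call a \emph{keel} and a \emph{post}. On the one rod that has no predecessor, the net force vanishes by conservation of momentum.
\end{itemize}
Each generation of rods turns the flow and slows it down on most of the area. All losses are polynomial in the generation number, while the scales decay faster than exponentially. This gives the modulus in (i).

\subsection{Notation}
We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$ with an absolute constant, and $a\approx b$ when $a\lesssim b\lesssim a$. The letter $m$ denotes an absolute exponent that may increase from line to line. Constants $C_*$ may depend on the parameters $n_0,w_0$ below, but never on the indices $n,N$.

\subsection{Paper outline}
Section~\ref{s:blocks} describes the geometry and states the two main propositions, from which Section~\ref{s:proofs} deduces the results above. The dissipation estimate is proved in Section~\ref{s:diss}. Sections~\ref{s:cores} and~\ref{s:rods} treat cores and rods, and Section~\ref{s:constr} assembles the flow.

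\section{Building blocks for the proof of Theorem~\ref{t:main}}\label{s:blocks}

\subsection{Axisymmetric flows}
Let $(r,\theta,z)$ be cylindrical coordinates and put
\[
x=(z,r)\in\Omega:=(\R/4\Z)\times(\tfrac12,\tfrac32),\qquad x_0=(0,1),\qquad L\psi=-\dv(r^{-1}\nabla\psi).
\]
Suppose that $\psi\in C^2$, that $B,H\in C^1$ with $H>0$, and that for some continuous functions $B',H'$
\begin{equation}\label{e:BH}
\nabla B=B'\nabla\psi,\qquad \nabla H=H'\nabla\psi,\qquad L\psi=r^{-1}H'-rB'.
\end{equation}
This is the Bragg--Hawthorne equation. It says that
\begin{equation}\label{e:u}
u=r^{-1}\big(\partial_r\psi\,\mathbf e_z-\partial_z\psi\,\mathbf e_r+\sqrt{2H}\,\mathbf e_\theta\big)
\end{equation}
satisfies $u\times\operatorname{curl}u=\nabla B$. Thus $u$ is a steady Euler flow with pressure $B-\frac12|u|^2$.

Let $G$ denote the Dirichlet Green function of $L$ in $\Omega$, and also the corresponding operator. We have $L(\sqrt r\,\varphi)=r^{-1/2}(-\Delta+\frac34r^{-2})\varphi$. Hence the usual expansion of the Green function of a Schr\"odinger operator gives, for $j\ge1$ and $|x'-x_0|\le\frac14$,
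\begin{equation}\label{e:G}
|\nabla^jG(x,x')|\le \frac{C_j}{|x-x'|^{j}},\qquad
\Big|\nabla^j\Big(G(x,x')+\frac{r_*}{2\pi}\log|x-x'|\Big)\Big|\le C_j\,t\,\frac{\big|\log|x-x'|\big|}{|x-x'|^{j}} .
\end{equation}
The derivatives may act on either variable. In the second bound, $x$ and $x'$ lie within distance $t\le\frac18$ of a point with radial coordinate $r_*$.

We refer to signed measures on $\Omega$ as charges. The \emph{axial force} on a charge $\mu$ in the field $\psi$ is $\int\partial_z\psi\,d\mu$. Since $G$ is symmetric and invariant under translations in $z$, bounded densities obey the law of action and reaction:
\begin{equation}\label{e:newton}
\int\partial_z(G\mu')\,d\mu=-\int\partial_z(G\mu)\,d\mu'.
\end{equation}

\subsection{Strips}
We first choose a large integer $n_0$, and then a small $w_0>0$. For $n\ge-1$ put
\[
M_n=(n+n_0)^2,\qquad \delta_n=M_n^{-1}.
\]
A \emph{strip} $S$ of level $n\ge0$ is a closed parallelogram. Its long sides have length $l_n=M_n^4w_n$ and make the angle $(-1)^n\pi/6$ with the $z$-axis. Its short sides have length $w_n$ and make the opposite angle. It carries affine coordinates $(\xi,\eta)\in[0,1]^2$, with $\xi$ running across it and $\eta$ along it. We write
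\[
Q_j=Q_j(S)=\{j\delta_n\le\xi,\eta\le1-j\delta_n\},\qquad
A=A(S)=\{5\delta_n\le\min(\eta,1-\eta)\le6\delta_n\}.
\]

There is one strip $S_0$ of level $0$, centred at $x_0$. Given $S$ of level $n$, set
\[
h_n=(1-16\delta_n)(M_nM_{n+1})^{-4},\qquad \eta_j=8\delta_n+jh_n\quad(j\in\Z).
\]
The lines $\eta=\eta_j$ cut $Q_8(S)$ into strips of level $n+1$, the \emph{children} of $S$. Thus $w_{n+1}=h_nl_n$ and $l_{n+1}=(1-16\delta_n)w_n$. The child $S^j$ between $\eta_j$ and $\eta_{j+1}$ gets the coordinates
\begin{equation}\label{e:child}
\xi'=\frac{\eta-\eta_j}{h_n},\qquad
\eta'=\begin{cases}\tilde\xi,& j\text{ even},\\ 1-\tilde\xi,& j\text{ odd},\end{cases}
\qquad\text{where }\tilde\xi=\frac{\xi-8\delta_n}{1-16\delta_n}.
\end{equation}
We write $S'\prec S$ if $S'$ is a descendant of $S$, and $S'\preceq S$ to allow equality.

Let $K_n$ be the union of the strips of level $n$ and $K=\bigcap_nK_n$. For large $n_0$ we have $\prod_n(1-16\delta_n)\ge\frac12$, so $|K|>0$. Let $\cK\subset\T^3$ be obtained by rotating $K$ about the axis. Put $w_{-1}=l_0$. Since $w_{n+1}\approx M_n^{-4}w_n$, we may take $w_0$ so small that
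\begin{equation}\label{e:tiny}
w_n\le M_n^{-10^5}\qquad\text{for all }n\ge-1 .
\end{equation}

Define fluxes by $\Phi_0=l_0w_0$ and $\Phi_{n+1}=h_n\Phi_n$, so that $\Phi_n\approx l_nw_n$. On a strip $S$ of level $n$ let $\chi=\chi_0(\xi)\chi_0(\eta)$ be a cutoff that is supported in $Q_2$, equals $1$ on $Q_3$, and satisfies $|\chi_0^{(j)}|\le C_jM_n^j$. The model stream function is
\begin{equation}\label{e:model}
\psi_S^*=\Phi_n\big(\xi+\chi\,(\eta-\xi)\big).
\end{equation}
Near $\partial S$ it describes a uniform flow along $S$. In $Q_3$ it describes a much slower flow across $S$, that is, along its children. Indeed, on each child $\Phi_n\eta=\Phi_{n+1}\xi'+\mathrm{const}$.

When working at level $n$ we drop the index from $M,\delta,w,l,h,\Phi$. In Sections~\ref{s:rods} and~\ref{s:constr} we often use \emph{level $n$ units}: lengths and velocities are measured in $w_n$, charges and stream functions in $w_n^2$, and forces in $w_n^3$. In these units $l\approx\Phi\approx|S|\approx M^4$ and $w_{n+1}\approx M^{-4}$. Also $M_{n\pm1}\approx M$.

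\subsection{Construction of the vector field}

\begin{proposition}\label{p:flow}
For every $N\ge1$ there is a solution $(\psi,B,H)$ of \eqref{e:BH} with $H\ge\frac12$, and with $\psi=0$, $H=1$ for $|r-1|\ge\frac14$, such that the following hold.
\begin{enumerate}
\item[(i)] $\nabla\psi$ and $H$ have modulus of continuity $C_*t|\log t|^m$. On $K_n$, $1\le n\le N$, we have $|\nabla\psi|+|H-1|\le M_n^mw_n$.
\item[(ii)] On every strip $S$ of level $1\le n\le N$ we can write $\psi=\psi_S^*+Z_S+E_S$. Here $Z_S$ is Lipschitz and supported in $Q_8$, $|Z_S|\lesssim w^2$, and
\begin{align}
\int_A|\nabla E_S|&\lesssim M^3\log M\;w\,|A|,\label{e:E1}\\
\int_{Q_4\setminus Q_8}|\nabla E_S|&\lesssim M^{-11}\,w\,|S|,\label{e:E2}\\
\int_{Q_4}|\nabla E_S|&\lesssim M^{-1}\log M\;w\,|S|.\label{e:E3}
\end{align}
\end{enumerate}
\end{proposition}

For $|r-1|\ge\frac14$ the field \eqref{e:u} equals $\sqrt2\,r^{-1}\mathbf e_\theta$. We multiply it by a smooth function of $r$ that equals $1$ on $[\frac34,\frac54]$ and has compact support in $(\frac12,\frac32)$. Every field $V(r)\mathbf e_\theta$ is steady, with pressure $\int V^2r^{-1}dr$. Extending by zero, we therefore obtain a steady $C^1$ Euler flow $u_N$ on $\T^3$.

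\subsection{Anomalous dissipation}

\begin{proposition}\label{p:diss}
Let $\kappa_n=w_n^2$. For each $T>0$ there are $c>0$ and $n_1$ such that, whenever $N\ge n\ge n_1$, the solution of \eqref{e:ad} with drift $u_N$ and datum $1_\cK$ satisfies $\cD_{\kappa_n}(T)\ge c$.
\end{proposition}

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:flow}(i), a subsequence of $u_N$ converges in every $C^\alpha$, $\alpha<1$. The limit $u$ is a steady weak solution and satisfies (i) and (ii).

Let $\rho,\rho'$ solve \eqref{e:ad} with the same bounded datum and with drifts $v,v'$. The energy estimate for their difference gives
\begin{equation}\label{e:stab}
\kappa\int_0^T\|\nabla(\rho-\rho')\|_{L^2}^2\,dt\le\kappa^{-1}\|\rho_{in}\|_{L^\infty}^2\int_0^T\|v-v'\|_{L^2}^2\,dt .
\end{equation}
So we may let $N\to\infty$ in Proposition~\ref{p:diss} with $n$ fixed. This proves \eqref{e:anomaly} for $\rho_{in}=1_\cK$ and all $T>0$.

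The map $\rho_{in}\mapsto\cD_\kappa(T)^{1/2}$ is a seminorm bounded by $\|\rho_{in}\|_{L^2}$. Hence \eqref{e:anomaly} holds for all data close to $1_\cK$ in $L^2$, including smooth ones. For the same reason the set $V_T$ of data with $\cD_{\kappa_n}(T)\to0$ is a closed subspace. It does not contain $C^\infty$, so $\bigcup_kV_{1/k}$ is meagre both in $L^2$ and in $C^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
By Proposition~\ref{p:flow}(i), $u=\sqrt2\,r^{-1}\mathbf e_\theta$ on $\cK$. Thus $1_\cK$ is a stationary solution of the transport equation. A weak-$*$ limit of $\rho_{\kappa_n}$ is a bounded solution with the same datum, and it loses $L^2$ norm. This proves (a).

For (b), choose $N=N(n)\ge n$ along the convergent subsequence, and let $v_n$ be a Leray solution with datum $u_N$. Since $u_N\in C^1$, the relative energy inequality gives $\sup_{t\le n}\|v_n-u_N\|_{L^2}\le\kappa_n$ if $\nu_n$ is small enough. Now use \eqref{e:stab} and Proposition~\ref{p:diss}.
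\end{proof}

\section{The dissipation estimate}\label{s:diss}

We prove Proposition~\ref{p:diss} by contradiction. Suppose that $\cD_{\kappa_n}(T)\to0$ along a sequence $n\to\infty$, with $N=N(n)\ge n$. Let $\bar\rho(t,x)$ be the angular mean of the solution. Then
\[
0\le\bar\rho\le1,\qquad w_n\|\nabla\bar\rho\|_{L^2((0,T)\times S_0)}\to0 .
\]
Write $\nabla^\perp=(\partial_r,-\partial_z)$, and let $Z$ be the sum of the functions $Z_S$ over the strips of level $n$. Let $\varphi$ be Lipschitz and supported in $S_0$, with $|\nabla\varphi|\le C_*/w_n$. Testing \eqref{e:ad} with $\varphi$ gives, uniformly in $t\le T$,
\begin{equation}\label{e:test}
\int\big(\bar\rho(t)-1_K\big)\varphi\,r\,dx=\int_0^t\!\!\int\bar\rho\;\nabla^\perp(\psi-Z)\cdot\nabla\varphi\,dx\,dt'+o(1).
\end{equation}
Indeed, the diffusion term is bounded by a multiple of $w_n^2\|\nabla\bar\rho\|_{L^2}\|\nabla\varphi\|_{L^2}$. So is the omitted term, because $\int\bar\rho\,\nabla^\perp Z\cdot\nabla\varphi=-\int Z\,\nabla^\perp\bar\rho\cdot\nabla\varphi$ and $|Z|\lesssim w_n^2$.

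We first show that the scalar stays on $K$. We then show that the flow carries it out of $K$ at a definite rate.

\step{Step 1: $\bar\rho\to1_K$ in $L^1(\Omega)$, uniformly in $t\le T$.}
Fix $\vartheta\in C_c^\infty(0,1)$ with $0\le\vartheta\le1$. Let $\varphi=\vartheta(\xi)\vartheta(\eta)$ on each strip of level $n$, and $\varphi=0$ elsewhere. For large $n$ its support in each strip lies in $Q_4$, where $\psi-Z=\Phi_n\eta+E_S$.

The contribution of $E_S$ to \eqref{e:test} tends to zero by \eqref{e:E3}. For $\Phi_n\eta$ we move the derivative from $\varphi$ to $\bar\rho$ and use $|\nabla(\Phi_n\eta)|\lesssim w_n$. So the left side of \eqref{e:test} tends to zero. We can take $\vartheta=1$ on most of $(0,1)$, and $|K_n\setminus K|\to0$. It follows that $\int_K(1-\bar\rho)\,r\,dx\to0$. The scalar is nonnegative and its total mass is conserved, which gives the claim.

\step{Step 2: A function that separates upstream from downstream.}
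Let $\beta_k$ be smooth and decreasing, equal to $1$ on $[0,5\delta_k]$ and to $0$ on $[6\delta_k,1]$, with $|\beta_k'|\lesssim M_k$. On each strip $S$ of level $k\le n$ we define, by downward induction on $k$,
\[
\phi_S=\beta_k(\eta)+\big(1-\beta_k(\eta)-\beta_k(1-\eta)\big)\sigma_S .
\]
If $k=n$, then $\sigma_S=\sigma(\xi)$ is a fixed smooth increasing function that equals $0$ for $\xi\le\frac14$ and $1$ for $\xi\ge\frac34$. If $k<n$, we define $\sigma_S$ by the following rules.
\begin{itemize}
\item On the child $S^j$, put $\sigma_S=1-\phi_{S^j}$ if $j$ is even and $\sigma_S=\phi_{S^j}$ if $j$ is odd.
\item Put $\sigma_S=0$ for $\xi\le8\delta_k$ and $\sigma_S=1$ for $\xi\ge1-8\delta_k$.
\item In the two remaining parts of $S$, extend $\sigma_S$ from the ends of $Q_8$ independently of $\eta$.
\end{itemize}
On the sides $\eta=0$, $\eta=1$, $\xi=0$ and $\xi=1$, the function $\phi_S$ equals $1$, $0$, $\beta_k(\eta)$ and $1-\beta_k(1-\eta)$ respectively. By \eqref{e:child}, two children adjacent to the line $\eta=\eta_j$ therefore give the same value of $\sigma_S$ there. It is $1-\beta_{k+1}(\tilde\xi)$ for even $j$ and $\beta_{k+1}(1-\tilde\xi)$ for odd $j$. So $\phi_S$ is Lipschitz.

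Let $\phi$ be $\phi_{S_0}$ times a fixed cutoff that is supported in $S_0$ and equals $1$ on $Q_8(S_0)$. For $1\le k<n$ we have $|\nabla\phi|\lesssim M_k/w_k$ on $K_k\setminus K_{k+1}$. On $K_n$ we have $|\nabla\phi|\lesssim1/w_n$. Hence $|\nabla\phi|\le C_*/w_n$ everywhere.

\step{Step 3: The flux across the level sets of $\phi$.}
Write $\{f,g\}=\partial_\xi f\,\partial_\eta g-\partial_\eta f\,\partial_\xi g$. Let $S$ have level $1\le k\le n$. We work on $S\setminus Q_8$ if $k<n$, and on all of $S$ if $k=n$. Integrals in this step are taken with respect to $d\xi\,d\eta$.

The derivative $\partial_\eta\phi_S$ is $O(M_k)$ and is supported in $A$. In the lower half of $A$ it vanishes for $\xi\ge1-8\delta_k$, and in the upper half it vanishes for $\xi\le8\delta_k$. On its support, $\partial_\xi\psi_S^*$ can thus be nonzero only where $\min(\xi,1-\xi)\le3\delta_k$ and $|\eta-\xi|\le6\delta_k$. There $|\partial_\xi\psi_S^*|\lesssim\Phi_k$. Together with \eqref{e:E1}, this gives
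\[
\int|\partial_\xi(\psi_S^*+E_S)|\,|\partial_\eta\phi_S|\lesssim\Phi_k\,\frac{\log M_k}{M_k}.
\]

The derivative $\partial_\xi\phi_S$ is supported in $Q_4$, where $\partial_\eta\psi_S^*=\Phi_k$. If $k<n$, then $|\partial_\xi\phi_S|\lesssim M_k$ and $\int|\partial_\xi\phi_S|\lesssim\delta_k$. We use \eqref{e:E2} for the term $\partial_\eta E_S\,\partial_\xi\phi_S$. If $k=n$, then $|\partial_\xi\phi_S|\lesssim1$ and we use \eqref{e:E3}. We obtain
\begin{align*}
\int_{S\setminus Q_8}|\{\psi,\phi_S\}|&\lesssim\Phi_k\frac{\log M_k}{M_k}&&(k<n),\\
\int_S|\{\psi-Z_S,\phi_S\}+\Phi_n\sigma'(\xi)|&\lesssim\Phi_n\frac{\log M_n}{M_n}&&(k=n).
\end{align*}

The change of coordinates \eqref{e:child} reverses orientation exactly when $j$ is even, and this is exactly when $d\phi_S=-d\phi_{S^j}$. So the main terms of all strips of level $n$ have the same sign. The fluxes of all strips of a given level add up to a number in $[\Phi_0/2,\Phi_0]$. Therefore
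\[
\nabla^\perp(\psi-Z)\cdot\nabla\phi=\pm J+\sum_{k=0}^nJ_k ,
\]
where the terms have the following properties.
\begin{itemize}
\item $J$ is supported in $K_n$, with $0\le J\lesssim1$ and $\int J\,dx\ge\Phi_0/2$.
\item $\|J_k\|_{L^1}\lesssim\Phi_0M_k^{-1}\log M_k$ for $1\le k\le n$.
\item For fixed $k$, the function $J_k$ vanishes on $K$ and is bounded uniformly in $n>k$.
\end{itemize}

Now take $\varphi=\phi$ and $t=T$ in \eqref{e:test}. By Step~1, the left side tends to zero. So does $\iint\bar\rho\,J_k$ for each fixed $k$. The series $\sum_kM_k^{-1}\log M_k$ converges, so the total contribution of the $J_k$ tends to zero. But Step~1 also gives $\liminf\iint\bar\rho\,J\ge T\Phi_0/2$. This contradiction proves Proposition~\ref{p:diss}. \qed

\section{Vortex cores}\label{s:cores}

Let $\mathbb D$ be the closed unit disc, with variable $X$. Let $\mathsf N$ be convolution with $-\frac1{2\pi}\log|X|$. Take the positive radial solution of $-\Delta V=V^2$ in $\{|X|<\frac12\}$ with zero boundary values. Continue it harmonically and multiply it by a constant. This gives a radially decreasing function $W$, and a function $f(t)=c\,t_+^2$ with $c>0$, such that
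\[
-\Delta W=f(W)\ \text{ in }\R^2,\qquad\int f(W)=1 .
\]
Put $\mathcal P(t)=\int_0^tf$. Let $Y_\epsilon=\big(1-(1+\epsilon X_2)^{-2}\big)/(2\epsilon)$, with $Y_0=X_2$.

\begin{lemma}\label{l:core}
There are absolute constants $c_0,C_0>0$ with the following property. Let $a\in C(\mathbb D)$ and $\epsilon\in\R$ satisfy $\|a\|_\infty,|\epsilon|\le c_0$. Then there are $\Psi\in C(\mathbb D)$ and $\lambda\in\R^2$, depending continuously on $(a,\epsilon)$, such that $|\Psi|\le C_0$, $|\lambda|\le\frac1{10}$, $\Psi<0$ for $|X|\ge\frac34$, and
\begin{equation}\label{e:profile}
\varpi=f(\Psi)(1+\epsilon X_2)(1+\lambda_1X_1+\lambda_2Y_\epsilon)
\end{equation}
satisfies $0\le\varpi\le C_0$, $\int\varpi=1$ and $\Psi=\mathsf N\varpi+a+\mathrm{const}$.
\end{lemma}

\begin{proof}
We apply the implicit function theorem to
\[
(\Psi,b,\lambda)\mapsto\Big(\Psi-\mathsf N\varpi-a-b,\ \int\varpi-1,\ \int X\varpi\Big)
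\]
on $C(\mathbb D)\times\R\times\R^2$, at $a=0$, $\epsilon=0$, $\Psi=W$, $\lambda=0$. The derivative is a compact perturbation of the identity, so it is enough to show that it is injective.

An element $(\dot\Psi,\dot b,\dot\lambda)$ of the kernel extends to a solution of
\[
-\Delta\dot\Psi=f'(W)\dot\Psi+f(W)\,\dot\lambda\cdot X\quad\text{in }\R^2 .
\]
The right side has zero mean, so $\dot\Psi$ is bounded and $\nabla\dot\Psi=O(|X|^{-2})$. Testing with $\partial_iW$ gives $\dot\lambda_i\int\mathcal P(W)=0$. Hence $\dot\lambda=0$.

The bounded solutions of $-\Delta\dot\Psi=f'(W)\dot\Psi$ are spanned by $\partial_1W$ and $\partial_2W$ \cite{DY}. Indeed, the regular radial solution $X\cdot\nabla W+2W$ is unbounded. The first angular mode gives $\partial_iW$. Higher modes are excluded by Sturm comparison with $-W'>0$. Finally, the linearized condition on $\int X\varpi$ removes the translations, and then $\dot b=0$.
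\end{proof}

A \emph{profile} is a function $\varpi$ supported in $\{|X|\le\frac34\}$ with $0\le\varpi\le C_0$ and $\int\varpi=1$. The \emph{core} with centre $y$, radius $\varepsilon$, charge $\gamma'$ and profile $\varpi$ is the density $\gamma'\varepsilon^{-2}\varpi((x-y)/\varepsilon)$.

\section{Rods}\label{s:rods}

Fix $N$. From now on we use only strips of level at most $N$. Put
\[
D_n=M_n^{-100}w_n,\qquad q_n=M_n^{-40}w_n^2,\qquad\tau_n=M_n^{-300}.
\]

\subsection{Setup}
Let $S$ have level $n$. For each $j$ with $\delta\le\eta_j\le1-\delta$, the strip $S$ has a \emph{rod} of level $n$ on the line $\eta=\eta_j$. Its \emph{foot} is the point of this line with $\xi=0$. The rod starts at distance $D_n$ from its foot and ends at $\xi=1-\delta$. So $S$ has $\approx M^8$ rods, with spacing $\approx w_{n+1}$.

We add a \emph{root rod} $R_0$ of level $-1$, namely the side $\xi=0$ of $S_0$. The side $\xi=0$ of any strip lies on a rod of the previous level, and we say that the strip is \emph{anchored} on that rod. The rods are disjoint, and each makes an angle $\pm\pi/6$ with the $z$-axis.

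A function $\zeta_S$ is an \emph{admissible corrector} if
\begin{equation}\label{e:adm}
\supp\zeta_S\subset Q_2,\qquad L\zeta_S=0\text{ in }Q_3,\qquad\|\nabla^j\zeta_S\|_\infty\le C_j\Phi(M/w)^j\quad(j\le12).
\end{equation}
The absolute constants $C_j$ are fixed in Step~1 of Section~\ref{s:constr}.

\step{Line charges.} A rod $R$ of level $n$ carries a line charge $\bar\mu_R$ made of three parts.
\begin{itemize}
\item The \emph{load} is $h|S|\,L\zeta_S(\xi,\eta_j)\,d\xi$. For $R_0$, the load is the charge $w_0^2$ spread uniformly.
\item The \emph{keel} is a charge $k_R$ with $|k_R|\le q_n$, spread uniformly over the initial piece of $R$ of length $D_n$. The root rod has no keel.
\item For each rod $R'$ of the strip anchored on $R$, if there is such a strip, $R$ carries the \emph{post} $\Pi_{R'}$. This is the charge $q_{n+1}$, spread uniformly over the piece of $R$ of length $D_{n+1}/10$ centred at the foot of $R'$.
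\end{itemize}
Let $\Lambda_S$ be the sum of all keels and posts that lie on the rods of $S$. In level $n$ units,
\begin{equation}\label{e:sizes}
\|\bar\mu_R\|\lesssim M^2,\qquad\|\Lambda_S\|\lesssim M^{-32},\qquad\text{the line density of }\bar\mu_R\text{ is at most }M^{61},
\end{equation}
where $\|\cdot\|$ is the total variation.

\step{Chains.} We now replace $\bar\mu_R$ by cores. With $\tau=\tau_n$, put
\[
s=\tau^6|R|,\qquad d=\tau^2s,\qquad\varepsilon=\tau^3d,\qquad\gamma=w_n^2,
\]
where $|R|\approx w_n$ is the length of $R$. Let $y_0,\dots,y_I$ be the points that divide $R$ into pieces of length $s$. Let $g_i$ be the $\bar\mu_R$-charge of the part of $R$ nearest to $y_i$. Choose \emph{shifts} $\sx_i$ and \emph{tilts} $\st_i$ with
\begin{equation}\label{e:shifts}
\sx_0=0,\qquad|\sv_i|\le\tau s\ \text{ for }\sv_i:=\sx_i-\sx_{i-1},\qquad|\st_i|\le\tau^2d .
\end{equation}
At the node $i$ we put two cores of radius $\varepsilon$ with arbitrary profiles. The lower one has centre $y_i+(\sx_i,0)$ and charge $-\gamma$. The upper one has centre $y_i+(\sx_i+\st_i,d)$ and charge $\gamma+g_i$.

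Let $\mu_R$ be the sum of these cores, and $\mu_S$ the sum of $\mu_R$ over the rods of $S$. In level $n$ units, $\mu_R$ is obtained from $\bar\mu_R$ by moving the charge a distance $O(\tau)$ and adding $O(1/s)$ dipoles of length $O(d)$. Hence $\mu_R-\bar\mu_R$ is a superposition of differences of two point masses, both within $O(\tau)$ of $R$, and
\begin{equation}\label{e:cost}
\text{the total moment (mass times separation) of these pairs is }O(M^2\tau).
\end{equation}

\subsection{Potential estimates}
The rods of $S$ are designed to generate the stream function $\zeta_S$. Put
\[
e_S=G\mu_S-\zeta_S,\qquad\cC_S=Q_1\setminus Q_4,\qquad\cE_S(x)=M^{-12}\int_S\frac{dx'}{|x-x'|}.
\]

\begin{lemma}\label{l:err}
Let $S$ have level $n$, and let the data above be arbitrary subject to their stated bounds.
\begin{enumerate}
\item[(i)] Let $x\notin\cC_S$ be at distance at least $D_{n+1}/100$ from the rods of $S$. Let $\Lambda$ be a sum of some of the keels and posts in $\Lambda_S$, which includes all those within distance $M^{-10}w$ of $x$. Then $|\nabla(e_S-G\Lambda)(x)|\le\cE_S(x)$.
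\item[(ii)] $\int_{\Omega\setminus\cC_S}(|\nabla e_S|-\cE_S)_+\le M^{-12}w|S|$.
\item[(iii)] The integral of $|\nabla e_S|$ over any disc of radius $w$ is $O(w^3M^3\log M)$.
\item[(iv)] $|\nabla e_S|\le M^mw$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
We use level $n$ units. Put $\omega(x)=1/(1+\dist(x,S))$, so that $\cE_S\gtrsim M^{-12}\omega$. Since $\zeta_S=GL\zeta_S$,
\[
e_S=G(\text{loads}-L\zeta_S)+G\Lambda_S+\sum_RG(\mu_R-\bar\mu_R).
\]

The gradient of the first term is the error of the trapezoidal rule in the direction of $\eta$, with step $\approx M^{-4}$, for the integrand $\nabla_xG(x,\cdot)\,L\zeta_S$. If $x\notin\cC_S$, then $|x-x'|\gtrsim1/(M\omega(x))$ for $x'\in\supp L\zeta_S$. So the integrand has compact support and its tenth derivatives are $O(M^{17}\omega(x))$. By Poisson summation, the error is
\[
O\big(M^{-40}M^{17}|S|\,\omega\big)=O(M^{-19}\omega).
\]
The keels and posts at distance at least $M^{-10}$ from $x$ contribute $O(M^{-22}\omega)$, by \eqref{e:sizes}. Since $D_{n+1}\approx M^{-104}$, the last term contributes $O(M^8\cdot M^2\tau\cdot M^{208}\omega)$, by \eqref{e:G} and \eqref{e:cost}. This proves (i).

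If $|x_1-x_2|\le t$, the integral of $|\nabla G(\cdot,x_1)-\nabla G(\cdot,x_2)|$ over a disc of radius $\varrho\ge2t$ is $O(t\log(\varrho/t))$. So on a disc of radius $2l$ containing all rods of $S$ well inside it, the gradient of the last term has $L^1$ norm $O(M^{10}\tau\log M)$. The gradient of $G\Lambda_S$ has $L^1$ norm $O(M^{-28})$ there. Together with (i) and the bound for the first term, this proves (ii).

For (iii) it remains to treat the first term near $\cC_S$. First replace $L\zeta_S(\xi,\eta)$ by $L\zeta_S(\xi,\eta_j)$ for $\eta_j\le\eta<\eta_{j+1}$. This changes the density by $O(M^3)$, and the gradient of its potential by $O(M^3\log M)$. Then collapse each slab onto its rod. This moves a density of size $O(M^6)$ by a distance $O(M^{-4})$. By \eqref{e:G} and the bound in the previous paragraph, it costs $O(M^2\log M)$ in $L^1$ of a unit disc.

Finally, there are $O(M^8\tau^{-6})$ cores, and each generates a gradient $O(\tau^{-11})$. This gives (iv).
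\end{proof}

Strips of the same level have disjoint interiors, and $\sum_{k\ge n}M_k^{-12}\lesssim M_n^{-23/2}$. Therefore
\begin{equation}\label{e:sum}
\sum_{S'\preceq S}\cE_{S'}(x)\lesssim M^{-23/2}\int_S\frac{dx'}{|x-x'|},\qquad\text{and so}\qquad\sum_{S'\preceq S}\cE_{S'}\le M^{-11}w .
\end{equation}

\subsection{Stiffness}
The next lemma says that the axial forces inside a chain can be removed by shifts and tilts that obey \eqref{e:shifts}.

\begin{lemma}\label{l:stiff}
Let $R$ be a rod of level $n$, and let $r_*$ be the radial coordinate of one of its points. Suppose that $L\psi'=0$ and $|\nabla\psi'|\le M^{61}w$ within distance $D_{n+1}/4$ of $R$. Let $F_i^+$ and $F_i^-$ be the axial forces on the upper and lower cores of the node $i$ in the field $\psi'+G\mu_R$. Put $\Sigma=3r_*\gamma^2d^2/(2\pi s^4)$ and
\begin{equation}\label{e:update}
\hat\st_i=\st_i-\frac{2\pi d^2}{r_*\gamma^2}F_i^+,\qquad
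\hat\sv_k=\sv_k+\frac1\Sigma\sum_{i\ge k}(F_i^++F_i^-)\quad(k\ge1).
\end{equation}
Then $|\hat\st_i|\le\tau^2d$ and $|\hat\sv_k|\le\tau s$.
\end{lemma}

\begin{proof}
We use level $n$ units, so $\gamma=1$. By \eqref{e:G} and \eqref{e:tiny}, we may replace $G$ by $-\frac{r_*}{2\pi}\log|x-x'|$ between points of the chain. The relative error in the derivatives is $O(\tau^3)$.

A core exerts no force on itself, by \eqref{e:newton}. The force of the lower core on the upper core of the same node is
\[
\frac{r_*}{2\pi d^2}\,\st_i+O\Big(\frac{\tau^3}d\Big).
\]
The dipoles at the other nodes contribute $O(d/s^2)=O(\tau^4/d)$. The charges $g_j$ and the field $\psi'$ contribute $O(M^{61}\log M)$, which is smaller still. Hence $\hat\st_i=O(\tau^3d)$.

For the second bound, note that by \eqref{e:newton} the forces among the nodes $i\ge k$ cancel. Identify $(z,r)$ with the complex number $z+\mathrm ir$. At separation $\mathsf z$, two radial point dipoles of moment $d$ interact with the axial force
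\[
d^2\,\partial_z\partial_r\partial_{r'}\Big(-\frac{r_*}{2\pi}\log|x-x'|\Big)=-\frac{r_*d^2}\pi\operatorname{Re}\mathsf z^{-3}.
\]
For nodes $i<j$ we have $\mathsf z=(j-i)se^{\mathrm i\vartheta}+\sx_j-\sx_i$ with $\vartheta\in\{\pm\frac\pi6,\pm\frac{5\pi}6\}$. Thus $\cos3\vartheta=0$ and $\cos4\vartheta=-\frac12$. The force of the dipole $i$ on the dipole $j$ is therefore
\[
-\Sigma\left(\frac{\sx_j-\sx_i}{(j-i)^4}+O\Big(\frac{\tau^2s}{(j-i)^3}\Big)\right).
\]
The error accounts for the term quadratic in the shifts, the tilts, the ratios $d/s$ and $\varepsilon/d$, and the replacement of $G$.

The other contributions to $\sum_{i\ge k}(F_i^++F_i^-)$ are as follows.
\begin{itemize}
\item The charges $g_i$ acting on each other across the link $k$ give $O(M^{122})$.
\item The charges and the dipoles acting on each other give $O(M^{61}\tau^2\log M)$.
\item The field $\psi'$ gives $O(M^{63})$ on the charges. It gives $O(M^{165}\tau^2)$ on the dipoles, by the interior estimate for $\nabla^2\psi'$.
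\end{itemize}
All of these are much smaller than $\Sigma\tau s\approx\tau^{-1}=M^{300}$.

The pair $(k-1,k)$ cancels $\sv_k$ in \eqref{e:update}. There are at most $a$ pairs $i<k\le j$ with $j-i=a$, and $|\sx_j-\sx_i|\le a\tau s$ for each of them. So
\[
|\hat\sv_k|\le\tau s\sum_{a\ge2}a^{-2}+\tfrac1{10}\tau s\le\tau s .\qedhere
\]
\end{proof}

\section{Construction of the vector field: proof of Proposition~\ref{p:flow}}\label{s:constr}

Let $U$ be the disc of radius $l_0^{1/2}$ about $x_0$. To make $\psi$ vanish near $\partial\Omega$, we surround the rods by a weak \emph{shield} of vorticity $-\varsigma$. We require
\[
0\le\varsigma\le C_3w_0^2,\qquad\varsigma=0\text{ in }U .
\]
Let $\mathsf b$ be the continuous function that equals $C_2w_0\sqrt t$ on $[0,C_1w_0^2]$, is affine on $[C_1w_0^2,2C_1w_0^2]$, and vanishes elsewhere. The absolute constants $C_1,C_2$ are chosen in Step~4, and $C_3=2C_2\sqrt{C_1}$.

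A \emph{state} consists of admissible correctors $\zeta_S$, keel charges, shifts, tilts and profiles for all strips and rods, together with a shield. Give the correctors the $C^{11}$ topology, and the profiles and the shield the weak-$*$ topology. The states then form a compact convex set. The stream function of a state is
\[
\psi=G\big(\mu_{R_0}+\mu[S_0]-\varsigma\big),\qquad\text{where }\mu[S]=\sum_{S'\preceq S}\mu_{S'}.
\]
Steps 1--3 define a continuous map of the set of states into itself. New data are marked by hats.

\step{Step 1: Correctors.}
We define the \emph{ambient field} $a_S$ of each strip from the top down, starting with $a_{S_0}=G(\mu_{R_0}-\varsigma)$. Given $a_S$, let $c_S$ be its value at the centre of $S$ minus $\Phi/2$. Let $\Theta_S$ be the linear combination of $1,z,r^2$ that has the same value and gradient as $c_S+\Phi\eta$ at the centre. Then $L\Theta_S=0$, and
\begin{equation}\label{e:Theta}
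|\nabla(\Theta_S-\Phi\eta)|\lesssim wl\le M^{-100}w\quad\text{on }S .
\end{equation}
Put
\[
\hat\zeta_S=\chi\,(\Theta_S-a_S).
\]
Let $\hat\mu_R$, $\hat\mu_S$ and $\hat e_S$ be built from $\hat\zeta_S$ and the remaining old data. Define
\[
\psi_S=a_S+G\hat\mu_S+\sum_{S'\text{ child of }S}G\mu[S'],\qquad a_{S'}=\psi_S-G\mu[S']\quad\text{for each child }S'.
\]

We claim that $La_S=0$ and $|a_S-c_S|\le2\Phi$ in $Q_1(S)$, and that for level $n\ge1$
\begin{equation}\label{e:amb}
|\nabla(a_S-\Phi\xi)|\le M^{-6}w\quad\text{in }Q_1(S).
\end{equation}
By interior estimates, the claim implies that $\hat\zeta_S$ satisfies \eqref{e:adm} with absolute constants $C_j$. This is how we fix those constants.

None of the charges that generate $a_S$ lies in $Q_1(S)$, so $La_S=0$ there. For $S_0$, the load and posts of $R_0$, the remainder \eqref{e:cost} and the shield generate a gradient $O(M^{-4}w_0\log M)$ in $Q_1$. This proves the claim at level $0$.

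Now let $S$ be a child of a strip $P$ for which the claim holds. Since $a_P+\hat\zeta_P=\Theta_P$ in $Q_3(P)$, we have
\begin{equation}\label{e:ambient}
a_S=\Theta_P+\hat e_P+\sum_{S'\prec P,\ S'\not\preceq S}e_{S'}\quad\text{on }S.
\end{equation}
At the points of $Q_1(S)$, Lemma~\ref{l:err}(i) applies to every error term with $\Lambda=0$. By \eqref{e:sum}, their gradients add up to at most $M_{n-1}^{-11}w_{n-1}\lesssim M^{-7}w$. Together with \eqref{e:Theta} for $P$ and \eqref{e:child}, this gives \eqref{e:amb} and the claim.

\step{Step 2: The field near a rod.}
Let $R$ be a rod of a strip $S$ of level $n$, and put $\psi'=\psi_S-G\hat\mu_R$. Let $x$ be within distance $D_{n+1}/4$ of $R$. There is at most one keel of level $n+1$ within distance $M_{n+1}^{-10}w_{n+1}$ of $x$. Call it $\Lambda_x$, and put $\Lambda_x=0$ if there is none. In level $n$ units,
\begin{equation}\label{e:near}
|\nabla(\psi'-G\Pi_R-G\Lambda_x)(x)|\le M^{15}.
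\end{equation}
To see this, consider the three sources of $\psi'$.
\begin{itemize}
\item By \eqref{e:ambient}, \eqref{e:sum} and Lemma~\ref{l:err}(i), used for $P$ with $\Lambda=\Pi_R$, we have $|\nabla(a_S-G\Pi_R)|\lesssim M^4$. For $S_0$ this follows directly from \eqref{e:sizes} and \eqref{e:cost}.
\item The other rods of $S$ are at distance $\gtrsim M^{-4}$. By \eqref{e:sizes} and \eqref{e:cost} they contribute $O(M^{14})$.
\item The correctors of the descendants of $S$ vanish near $x$. Apart from $G\Lambda_x$, the descendants contribute $O(M^{-11})$, by Lemma~\ref{l:err}(i) and \eqref{e:sum}.
\end{itemize}
Furthermore,
\[
|\nabla G\Pi_R|\lesssim q_n/D_n=M^{60},\qquad|\nabla G\Lambda_x|\lesssim q_{n+1}/D_{n+1}\approx M^{56}.
\]
So $\psi'$ satisfies the hypotheses of Lemma~\ref{l:stiff}. The same holds for $R_0$, with $\psi'=\psi-G\mu_{R_0}$; here there is no term $\Pi_R$, and only the shield and the subtree of $S_0$ contribute.

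\step{Step 3: The remaining updates.}
We define the new shifts and tilts by \eqref{e:update}.

For $R\ne R_0$ let $F_R=\int\partial_z\psi'\,d\hat\mu_R$ be the total axial force on $R$. Let $\varrho_R$ be the mean of $\partial_zG\Pi_R$ over the keel of $R$. The vector from a point of the post to a point of the keel has length $\approx D_n$. Its $z$-component has the same order and a fixed sign. So $|\varrho_R|\approx M^{60}$ by \eqref{e:G}.

By \eqref{e:cost}, replacing $\hat\mu_R$ by its line charge changes $F_R$ by $O(M^{167}\tau)$. We estimate the three parts of the line charge using \eqref{e:near}.
\begin{itemize}
\item On the load, $\Lambda_x=0$ and $|\nabla G\Pi_R|\le1$. The load contributes $O(M^{17})$.
\item On the keel, $\Lambda_x=0$. The keel contributes $k_R\varrho_R+O(1)$.
\item There are $O(M^8)$ posts on $R$. Each has charge $q_{n+1}\approx M^{-48}$ and sits in a field $O(M^{56})$. They contribute $O(M^{16})$.
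\end{itemize}
Hence the new keel charge
\[
\hat k_R:=k_R-F_R/\varrho_R
\]
is $O(M^{-43})$, and so $|\hat k_R|\le q_n$.

Next consider a core of $\hat\mu_R$ with centre $y=(z_*,r_*)$, charge $\gamma'$ and profile $\varpi$. On $\mathbb D$ put
\[
a(X)=\frac{\psi_S(y+\varepsilon X)}{\gamma'r_*}-\mathsf N\varpi(X)-\mathrm{const},
\]
where the constant makes $a(0)=0$. For $R_0$ we use $\psi$ in place of $\psi_S$. All other charges together generate a gradient $O(\gamma/d)$ on this core. By \eqref{e:G}, the potential of the core itself differs from its flat version by a negligible amount. So $|a|+|\nabla a|\lesssim\varepsilon/d=\tau^3$. We let $\hat\varpi$ be the profile given by Lemma~\ref{l:core} for $a$ and $\epsilon=\varepsilon/r_*$.

Finally, put $\hat\varsigma=r\,\mathsf b(\psi)1_{\Omega\setminus U}$.

The operator $G$ takes bounded weak-$*$ convergent sequences to $C^1$ convergent ones, so the map just defined is continuous. By the Schauder--Tychonoff theorem it has a fixed point. From now on we consider this state. In it, $\psi_S=\psi$ for every $S$.

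\step{Step 4: The shield.}
Let $\psi_1=\psi+G\varsigma$ be the potential of all the cores. Outside $U$ the correctors vanish. By Lemma~\ref{l:err}(i), the first bound in \eqref{e:sum}, and \eqref{e:sizes}, \eqref{e:cost} for $R_0$,
\[
\big|\nabla\big(\psi_1-w_0^2G(\cdot,x_0)\big)\big|\le M_0^{-5}w_0^2/|x-x_0|\quad\text{outside }U.
\]
Integrate from $\partial\Omega$. We find that $\psi_1\le C_1w_0^2$ for $|r-1|\ge\frac18$, with an absolute constant $C_1$, and that $\psi_1\ge\frac1{20}w_0^2|\log l_0|$ on $\partial U$.

We also have $0\le G\varsigma\lesssim w_0^2$. So for small $w_0$, $\psi>2C_1w_0^2$ near $\partial U$, and $\mathsf b(\psi)=0$ there. Outside $U$ we have $L\psi=-r\,\mathsf b(\psi)$, and $\psi\ge0$ by the maximum principle.

On $\{|r-1|\ge\frac18\}$ consider
\[
\bar\psi=C_1w_0^2\,(2-8|r-1|)_+^4 .
\]
It satisfies $L\bar\psi+r\,\mathsf b(\bar\psi)\ge0$ if $C_2$ is a large multiple of $\sqrt{C_1}$. It is at least $\psi$ on the boundary of this region, and $\mathsf b$ is increasing on $[0,C_1w_0^2]$. By comparison, $\psi\le\bar\psi$. Thus $\psi=0$ for $|r-1|\ge\frac14$.

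Define $H=1$ off the cores. Define $B=\int_0^\psi\mathsf b$ outside $U$, and continue it into $U$ by a constant. Then \eqref{e:BH} holds off the cores. The axial force on the shield is zero, since $\varsigma\,\partial_z\psi=\partial_z(rB)$.

\step{Step 5: Equilibrium.}
The fixed point equations for the keels say that the total force on each rod $R\ne R_0$ vanishes. By \eqref{e:newton}, the forces on all cores and on the shield add up to zero. So the total force on $R_0$ vanishes too. The fixed point equations \eqref{e:update} now show that the force on every node vanishes, and then that the force on every core vanishes.

In a core, the profile has the form \eqref{e:profile} with $\Psi=\psi/(\gamma'r_*)+\mathrm{const}$. The force on the core is a nonzero multiple of
\[
\int\varpi\,\partial_1\Psi\,dX=-\lambda_1\int(1+\epsilon X_2)\,\mathcal P(\Psi)\,dX .
\]
Hence $\lambda_1=0$. Since $1+\epsilon X_2=r/r_*$, the vorticity in the core is
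\[
L\psi=f(\Psi)\,(b_1r+b_2r^{-1}),
\]
with constants $b_1,b_2=O(\gamma\varepsilon^{-3})$. Inside the core we add $\gamma'r_*b_2\mathcal P(\Psi)$ to $H$ and subtract $\gamma'r_*b_1\mathcal P(\Psi)$ from $B$. Both terms vanish near the boundary of the core.

The function $L\psi$ is H\"older continuous, so $\psi\in C^2$. Now \eqref{e:BH} holds in all of $\Omega$. In a core of level $n$ we have
\begin{equation}\label{e:corebounds}
|L\psi|\lesssim\tau_n^{-22},\qquad|H-1|\lesssim\tau_n^{-33}w_n,\qquad|\nabla H|\lesssim\tau_n^{-44}.
\end{equation}
In particular $H\ge\frac12$, by \eqref{e:tiny}.

\step{Step 6: Proof of (ii).}
For every strip $S$ put $Z_S=\sum_{S'\prec S}\zeta_{S'}$. Then $|Z_S|\lesssim\sum_{k>n}\Phi_k\lesssim w_n^2$, and
\begin{equation}\label{e:decomp}
\psi=\Theta_S+Z_S+\sum_{S'\preceq S}e_{S'}\quad\text{in }Q_3(S).
\end{equation}
By Lemma~\ref{l:err}(ii) and \eqref{e:sum},
\begin{equation}\label{e:L1}
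\sum_{S'\preceq S}\int_{S\setminus\cC_{S'}}|\nabla e_{S'}|\lesssim M^{-11}w|S|.
\end{equation}
Let $E_S=\psi-\psi_S^*-Z_S$. The set $Q_4\setminus Q_8$ misses every $\cC_{S'}$ with $S'\preceq S$. So \eqref{e:Theta}, \eqref{e:decomp} and \eqref{e:L1} give \eqref{e:E2}. For \eqref{e:E3} we must add the integrals over the sets $\cC_{S'}$ with $S'\prec S$. By Lemma~\ref{l:err}(iii) their sum is
\[
\lesssim\sum_{k>n}M_k^3\log M_k\;w_k|S|\lesssim M^{-1}\log M\;w|S| .
\]

For \eqref{e:E1}, let $P$ be the parent of $S$ and apply \eqref{e:decomp} to $P$. On $A$ we get
\[
E_S=(\Theta_P-\Phi\xi)+\big(\zeta_S-\Phi\chi(\eta-\xi)\big)+e_S+\sum_{S'\preceq P,\ S'\ne S}e_{S'}.
\]
The first two terms have gradient $O(w)$, by \eqref{e:Theta} and \eqref{e:amb}. The term $e_S$ is covered by Lemma~\ref{l:err}(iii). The set $A$ misses $\cC_{S'}$ for every $S'$ in the last sum. So by \eqref{e:L1} for $P$, that sum contributes
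\[
O\big(M^{-11}w_{n-1}|P|\big)=O(M^5w^3)=O(M^2w|A|).
\]

\step{Step 7: Proof of (i).}
At each level $k$, only boundedly many strips lie within distance $w_k$ of a given point. For these strips we use \eqref{e:adm} and Lemma~\ref{l:err}(iv). For all others we use Lemma~\ref{l:err}(i) and \eqref{e:sum}. This gives $|\nabla\psi|\le C_*$ everywhere. For $n\ge1$, applying \eqref{e:decomp} at level $n-1$, it also gives
\begin{equation}\label{e:speed}
|\nabla\psi|\le M_n^mw_n\quad\text{within distance }6w_n\text{ of }K_n .
\end{equation}
Together with \eqref{e:corebounds}, this proves the bound on $K_n$.

Now let $t=|x-x'|\le w_1$. Let $k\in[1,N]$ be the largest integer with $t\le w_k$ and $\dist(x,K_k)\le3w_k$, and put $k=0$ if there is none. Then $M_k\le C_*|\log t|^2$, and $|\nabla\psi|\le C_*M_k^mw_k$ in the disc of radius $3w_k$ about $x$. If $t>w_{k+1}$, this already gives the required bound for $|\nabla\psi(x)-\nabla\psi(x')|$.

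If $t\le w_{k+1}$, the disc of radius $3w_{k+1}$ about $x$ meets only cores of level at most $k$. So $|L\psi|\le M_k^m$ there, by \eqref{e:corebounds}. The interior log-Lipschitz estimate for $L$ then gives
\[
|\nabla\psi(x)-\nabla\psi(x')|\le C_*M_k^m\,t|\log t| .
\]

Finally, $H-1$ is a sum of bumps with disjoint supports. By \eqref{e:corebounds}, a bump of level $k$ has increments at most $M_k^m\min(t,w_k)$. Since $M_k\le C_*|\log w_k|^2$, this is at most $C_*t|\log t|^{2m}$. The proof of Proposition~\ref{p:flow} is complete. \qed

\end{document}
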